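\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title[Ergodic measures and small boundaries]{Ergodic measures, small boundaries and the classification of crossed product $C^\ast$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\alpha: G\curvearrowright X$ be a minimal action of a countably infinite amenable group on a compact metrizable space. We show that $\alpha$ has the small boundary property whenever its space $E_G(X)$ of ergodic invariant probability measures is $\sigma$-compact. In particular this holds whenever the invariant measures form a Bauer simplex, which solves a problem recorded by Ma. No freeness and no bound on the dimension of $E_G(X)$ is needed, while examples show that neither amenability nor minimality can be omitted. If $\alpha$ is also free and has dynamical comparison, then it is almost finite and its crossed product is classifiable. We also prove the uniform Rokhlin property for all free minimal actions of a class of amenable groups that contains every infinite virtually solvable group. For these actions the small boundary property is equivalent to mean dimension zero.
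\end{abstract}

\maketitle

\section{Introduction}

Let a countably infinite amenable group $G$ act freely and minimally on a compact metrizable space $X$. The crossed product $C(X)\rtimes_r G$ is then unital, simple, separable and nuclear, and it satisfies the UCT \cite{Tu}. Whether it falls under the classification by the Elliott invariant \cite{EGLN,GLN,TWW} depends on one further property, namely finite nuclear dimension or, equivalently, $\mathcal Z$-stability \cite{CETWW}. This property can fail even for $G=\mathbb Z$ \cite{GK}, and so one looks for dynamical conditions that guarantee it.

Kerr \cite{Kerr} found such a condition, almost finiteness. Kerr and Szab\'o \cite{KS} showed that it is the conjunction of dynamical comparison and the small boundary property. Glasner and Liu \cite{GL} recently proved that free actions of amenable groups on finite-dimensional spaces are always almost finite. On infinite-dimensional spaces the small boundary property is a real restriction \cite{LW}, and it is the subject of this paper.

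One way to obtain the small boundary property is to restrict the space $E_G(X)$ of ergodic invariant probability measures. It suffices that $E_G(X)$ be countable \cite{SW,LW}. Ma \cite{Ma} recorded the problem of whether, for free minimal actions of amenable groups, it suffices that $E_G(X)$ be compact, that is, that the simplex $M_G(X)$ of invariant probability measures be a Bauer simplex. He proved this when $E_G(X)$ is also zero-dimensional. Kerr, Kopsacheilis and Petrakos \cite{KKP} allowed any finite dimension, for minimal actions of arbitrary countably infinite groups. Elliott and Niu \cite{EN1} allowed infinite dimension, provided that the action has the uniform Rokhlin property (URP) of Niu \cite{Niu1}.

A second way is through mean dimension. The small boundary property implies mean dimension zero \cite{LW}. The converse holds for free minimal actions of $\mathbb Z$ \cite{Lind} and $\mathbb Z^d$ \cite{GLT}, and more generally under the URP \cite{Niu2}. The URP is known for free minimal actions of $\mathbb Z^d$ \cite{Niu2} and, by work of Naryshkin \cite{NarURP}, of all abelian groups. For general amenable groups it is not known; see the discussions in \cite{KKP,GuL}.

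Our first theorem solves the Bauer simplex problem. It assumes neither the URP nor freeness, and it also covers the case of countably many ergodic measures. Throughout, $G$ is a countably infinite amenable group and $X$ is a nonempty compact metrizable space.

\begin{theorem}\label{A}
Let $\alpha: G\curvearrowright X$ be a minimal action. Suppose that $E_G(X)$ is $\sigma$-compact in the weak*-topology, as is the case when $M_G(X)$ is a Bauer simplex. Then $\alpha$ has the small boundary property.
\end{theorem}

Minimality is used only through a weaker condition, which for free actions is also necessary (Theorem \ref{general}). Examples \ref{nonminimal} and \ref{kazhdan} show that Theorem \ref{A} fails without minimality and without amenability, even for free actions with $E_G(X)$ compact.

Let $\mathfrak C$ denote the class of unital, simple, separable, stably finite, infinite-dimensional $C^\ast$-algebras of finite nuclear dimension that satisfy the UCT. Its members are classified by the Elliott invariant.

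\begin{theorem}\label{B}
Let $\alpha: G\curvearrowright X$ be a minimal free action such that $E_G(X)$ is $\sigma$-compact. If $\alpha$ has dynamical $m$-comparison for some $m\geq0$, then $\alpha$ is almost finite, and $C(X)\rtimes_r G$ is $\mathcal Z$-stable and belongs to $\mathfrak C$.
\end{theorem}

For many groups the same tools give a necessary and sufficient condition for the small boundary property, with no hypothesis on $E_G(X)$.

\begin{theorem}\label{C}
Let $\alpha: G\curvearrowright X$ be a minimal free action. Suppose that one of the following holds.
\begin{enumerate}
\item Every topologically free factor of $\alpha$ is essentially free.
\item Some finite index subgroup $G_0$ of $G$ has infinite normal subgroups $H_1$ and $H_2$, possibly equal, such that each element of $H_1$ has only finitely many conjugates under $H_2$.
\end{enumerate}
Then $\alpha$ has the URP, and it has the small boundary property if and only if it has mean dimension zero.
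\end{theorem}

Condition (ii) holds for all infinite virtually solvable groups, for all products of two infinite amenable groups, and for all amenable weakly branch groups, such as the Grigorchuk group. Condition (i) says that no factor of $\alpha$ is allosteric in the sense of Joseph \cite{Jos}.

\begin{corollary}\label{D}
Let $G$ be finitely generated of polynomial growth. A minimal free action $G\curvearrowright X$ is almost finite if and only if it has mean dimension zero. In that case, and in particular whenever $E_G(X)$ is $\sigma$-compact, $C(X)\rtimes_rG$ belongs to $\mathfrak C$.
\end{corollary}

Two questions are left open. We do not know whether Theorem \ref{C} holds without (i) or (ii), and we do not know whether the comparison hypothesis in Theorem \ref{B} is automatic.

The proofs rest on two lemmas. The first is a general position argument, in the spirit of \cite{Lind}: if the translates of a single function are cut at pairwise different levels, then all the cuts together have no more measure than the support of the function. The quantity that this controls, the average multiplicity of a cover, is studied by Meyerovitch \cite{Mey}. The second lemma makes any colouring of $X$ almost invariant by a local rule. It follows the greedy scheme of Ornstein and Weiss \cite{OW}, but uses the submodularity of edge boundaries in place of disjoint towers. The last step in the proof of Theorem \ref{A}, in which perturbations of a function are patched along an equidistributed partition, is due to Elliott and Niu \cite{EN1}. What is new is that we can build such a partition without Rokhlin towers. For Theorem \ref{C} we also adapt the colour reduction of Linial \cite{Linial} from distributed computing. Normal subgroups were used for a similar purpose in \cite{NarExt}.

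Section 2 contains definitions and standard facts. Theorem \ref{A} and the two examples are in Section 3, and Theorem \ref{C} is proved in Section 4. Section 5 deduces the results on crossed products.

\section{Preliminaries}

Actions are continuous, and $M_G(X)$ carries the weak*-topology. We write $\mu(f)$ for $\int f\,d\mu$, and abbreviate $\mu(\{x: f(x)=t\})$ to $\mu(f=t)$. A nonempty finite set $S\subset G$ is \emph{$(K,\epsilon)$-invariant} if $|KS\setminus S|\le\epsilon|S|$. For a nonempty finite set $F\subset G$ put
\[
A_Ff(x)=\frac1{|F|}\sum_{g\in F}f(gx).
\]
If $\pi:X\to Y$ is a factor map, then $\pi_*M_G(X)=M_G(Y)$ by amenability. An action on $Y$ is \emph{topologically free} if the points with trivial stabilizer are dense. It is \emph{essentially free} if, for each $s\ne e$, the set $\Fix(s)$ of points fixed by $s$ is null for every measure in $M_G(Y)$.

A \emph{colouring} of $X$ is a Borel map $c$ from $X$ to a finite set. Its \emph{boundary} $\partial c$ is the closed set of points that have no neighbourhood on which $c$ is constant.

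\begin{definition}[\cite{LW}]
An action has the \emph{small boundary property} if $X$ has a basis of open sets $V$ with $\mu(\partial V)=0$ for all $\mu\in M_G(X)$. It has \emph{mean dimension zero} if for every finite open cover $\mathcal U$ of $X$, every $\epsilon>0$ and all sufficiently invariant $S$, the cover $\bigvee_{s\in S}s^{-1}\mathcal U$ has a finite open refinement in which no point lies in more than $\epsilon|S|$ members.
\end{definition}

\begin{definition}[\cite{Kerr,Niu1}]
A \emph{castle} is a finite family of \emph{towers} $(S_i,V_i)$, with \emph{shapes} $S_i\subset G$ finite and \emph{bases} $V_i\subset X$, such that the \emph{levels} $sV_i$, for all $i$ and $s\in S_i$, are pairwise disjoint. An action has the \emph{uniform Rokhlin property} if for every finite $K\subset G$ and $\epsilon>0$ there is a castle $\{(S_i,\overline{V_i})\}$ with $V_i$ open, $S_i$ $(K,\epsilon)$-invariant, and $\mu(\bigsqcup_i S_iV_i)>1-\epsilon$ for all $\mu\in M_G(X)$.
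\end{definition}

\begin{definition}[\cite{Kerr}]
An action has \emph{dynamical $m$-comparison} if the following holds whenever $A$ is closed, $B$ is open and $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. There are a finite open cover $\mathcal U_0\sqcup\dots\sqcup\mathcal U_m$ of $A$ and elements $s_U\in G$ such that, for each $j$, the sets $s_UU$ with $U\in\mathcal U_j$ are pairwise disjoint subsets of $B$. The case $m=0$ is called \emph{dynamical comparison}.
\end{definition}

We use almost finiteness \cite{Kerr} only through the next theorem and Theorem \ref{kerr}.

\begin{theorem}[{\cite[Theorems 5.6 and 6.1]{KS}}]\label{ks}
A free action with the small boundary property has the URP. A free action is almost finite if and only if it has the small boundary property and dynamical $m$-comparison for some $m$.
\end{theorem}

The following three lemmas are standard. For the first two compare \cite[Lemma 3.2]{Ma}, \cite[Section 6]{Lind} and \cite[Section 2]{EN1}.

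\begin{lemma}\label{nbhd}
Let $\Omega\subset M_G(X)$ be compact, and let $A_1,\dots,A_n$ be closed sets with $\sum_i\mu(A_i)<\lambda$ for all $\mu\in\Omega$. Then there are open sets $U_i\supset A_i$ with $\sum_i\mu(\overline{U_i})<\lambda$ for all $\mu\in\Omega$.
\end{lemma}
\begin{proof}
The sets $\{\mu:\sum_i\mu(d(\cdot,A_i)\le1/k)<\lambda\}$ are open, increase with $k$ and cover $\Omega$. So one of them contains $\Omega$.
\end{proof}

For compact $\Omega\subset M_G(X)$ and $\epsilon>0$ put
\[
\mathcal O(\Omega,\epsilon)=\{f\in C(X,\mathbb R):\mu(f=0)<\epsilon\text{ for all }\mu\in\Omega\}.
\]

\begin{lemma}\label{baire}
Let $\Omega_1,\Omega_2,\dots$ be compact subsets of $M_G(X)$ whose union contains $E_G(X)$. If every $\mathcal O(\Omega_n,\epsilon)$ is dense in $C(X,\mathbb R)$, then the action has the small boundary property.
\end{lemma}
\begin{proof}
Each $\mathcal O(\Omega_n,\epsilon)$ is open by Lemma \ref{nbhd}. By Baire's theorem and the ergodic decomposition, the functions $f$ with $\mu(f=0)=0$ for all $\mu\in M_G(X)$ are dense. Given an open set $U$ and $x\in U$, choose such an $f$ that is positive at $x$ and negative off $U$, and take $V=\{f>0\}$.
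\end{proof}

\begin{lemma}\label{ergodic}
Let $\Omega\subset E_G(X)$ be compact, $\varphi\in C(X,\mathbb R)$ and $\gamma>0$. Then every sufficiently invariant $F$ satisfies $\int|A_F\varphi-\mu(\varphi)|\,d\mu<\gamma$ for all $\mu\in\Omega$.
\end{lemma}
\begin{proof}
For fixed $F$ the integral is continuous in $\mu$. By the mean ergodic theorem and compactness, there are $F_1,\dots,F_n$ such that each $\mu\in\Omega$ satisfies $\int|A_{F_j}\varphi-\mu(\varphi)|\,d\mu<\gamma/2$ for some $j$. If $F$ is sufficiently invariant, then $\|A_FA_{F_j}\varphi-A_F\varphi\|_\infty<\gamma/2$ for all $j$. The claim follows because $A_F$ is a contraction of $L^1(\mu)$ that fixes the constants.
\end{proof}

\section{Ergodic measures and the small boundary property}

This section proves Theorem \ref{A}. We begin with the two key lemmas, which are used again in Section 4.

A finite or infinite sequence of continuous functions $f_n:X\to[0,1]$ defines a factor map $\pi(x)=(f_n(gx))_{n,g}$ onto a closed shift-invariant subset $Y$ of a product of intervals. We say that $Y$ is a \emph{factor of weight less than $\delta$} if it arises in this way with
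\[
\sup_{\mu\in M_G(X)}\sum_n\mu(f_n>0)<\delta.
\]

\begin{lemma}\label{brick}
Let $Y$ be a factor of weight less than $\delta$, and let $O_1,\dots,O_N$ be an open cover of $Y$. Then there are closed sets $C_a\subset O_a$ that cover $Y$ and satisfy $\sum_a\nu(C_a)<1+\delta$ for all $\nu\in M_G(Y)$. Consequently there is a colouring $c$ of $Y$ with $c^{-1}(a)\subset O_a$ for all $a$ and $\nu(\partial c)<\delta$ for all $\nu\in M_G(Y)$.
\end{lemma}
\begin{proof}
Call a set $Q\subset Y$ a box if it is given by finitely many conditions $t<y_{n,g}<t'$, where the endpoints $t,t'$ are real numbers. Let $Q^+$ be the closed set given by the corresponding weak inequalities. By compactness $Y$ is covered by boxes $Q_1,\dots,Q_L$ such that each $Q_l^+$ lies in some $O_{a(l)}$. After moving the endpoints slightly outwards, we may assume that all the endpoints of all the boxes are nonzero and pairwise distinct.

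Let $\nu=\pi_*\mu$ with $\mu\in M_G(X)$. The set $Q_l^+\setminus Q_l$ is covered by sets $\{y_{n,g}=t\}$, one for each endpoint $t$ of $Q_l$. By invariance $\nu(y_{n,g}=t)=\mu(f_n=t)$. As the endpoints are distinct and nonzero,
\[
\sum_l\nu(Q_l^+\setminus Q_l)\le\sum_n\mu(f_n>0)<\delta.
\]
The closed sets $C'_l=Q_l^+\setminus\bigcup_{j<l}Q_j$ cover $Y$. A point that lies in $C'_l$ and in $C'_{l'}$ for some $l'>l$ belongs to $Q_l^+\setminus Q_l$. Hence $\sum_l1_{C'_l}\le1+\sum_l1_{Q_l^+\setminus Q_l}$, and we may take $C_a=\bigcup_{a(l)=a}C'_l$.

Finally let $c(y)=\min\{a:y\in C_a\}$. This map is constant near every point that lies in only one $C_a$, so $\nu(\partial c)\le\sum_a\nu(C_a)-1<\delta$.
\end{proof}

The order of the quantifiers in the next lemma matters: $T$ does not depend on the number of colours.

\begin{lemma}\label{smooth}
Let $K\subset G$ be finite and $\epsilon>0$. There is a finite set $T\subset G$ containing $e$ with the following property. For every finite set $I$ there is a finite set $R\subset G$ such that every colouring $c:X\to I$ gives rise to a colouring $\hat c:X\to I$ satisfying
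\begin{enumerate}
\item $\hat c(x)\in c(Tx)$ for all $x\in X$;
\item $\partial\hat c\subset R^{-1}\partial c$;
\item $\sum_{k\in K}\mu(\hat c\circ k\ne\hat c)\le\epsilon$ for all $\mu\in M_G(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $e\in K=K^{-1}$. Put $\lambda=\epsilon/(2+2|K|)$. Choose a finite set $S\ni e$ with
\[
|\{(k,s)\in K\times S:ks\notin S\}|\le\lambda^2|S|,
\]
and let $T=S^{-1}$. For $D\subset G$ and a finite set $C\subset D$ define
\[
\mathcal E_D(C)=|\{(k,g)\in K\times C:kg\in D\setminus C\}|-\lambda|C|.
\]
The first term is a sum of the functions $C\mapsto1_C(g)(1-1_C(kg))$, each of which is submodular. Therefore
\begin{equation}\label{submod}
\mathcal E_D(A\cup C)+\mathcal E_D(A\cap C)\le\mathcal E_D(A)+\mathcal E_D(C).
\end{equation}

Write $I=\{1,\dots,N\}$ and fix $x\in X$. Starting from $D_0(x)=G$, we define subsets $B_i(x)$ and $D_i(x)$ of $G$ for $i=1,\dots,N$. Call $C$ an \emph{$i$-piece} if there is a $v\in G$ with $c(vx)=i$ such that $C$ minimizes $\mathcal E_{D_{i-1}(x)}$ among the subsets of $D_{i-1}(x)\cap Sv$. Let $B_i(x)$ be the union of all $i$-pieces, and let $D_i(x)=D_{i-1}(x)\setminus B_i(x)$.

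No choices are involved, so $B_i(gx)=B_i(x)g^{-1}$ for all $g\in G$. Put
\[
\mathbf B_i=\{x:e\in B_i(x)\},\qquad \mathbf D_i=\{x:e\in D_i(x)\}.
\]
Then $g\in B_i(x)$ if and only if $gx\in\mathbf B_i$, and likewise for $D_i$. The sets $\mathbf B_1,\dots,\mathbf B_N,\mathbf D_N$ partition $X$. Define $\hat c=i$ on $\mathbf B_i$ and $\hat c=c$ on $\mathbf D_N$. Property (i) holds because $e\in Sv$ means $v\in T$.

Whether $g\in B_i(x)$ is decided by the colours $c(vx)$ for $v\in S^{-1}g$ and by the set $D_{i-1}(x)\cap KSS^{-1}g$. By induction, $\hat c(x)$ is a function of $(c(rx))_{r\in R}$ for a finite set $R$ that depends only on $K$, $S$ and $N$. So $\hat c$ is Borel and satisfies (ii).

To prove (iii), fix $\mu\in M_G(X)$. We first bound $\mu(\mathbf D_N)$. Let $i=c(x)$, write $D=D_{i-1}(x)$, and let $C$ be an $i$-piece for $v=e$. Then
\[
-\lambda|C|\le\mathcal E_D(C)\le\mathcal E_D(D\cap S)\le\lambda^2|S|-\lambda|D\cap S|.
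\]
Thus $|D_N(x)\cap S|\le|(D\cap S)\setminus C|\le\lambda|S|$. Integrating over $x$ gives $\mu(\mathbf D_N)\le\lambda$.

Next let $i$ be arbitrary, and again write $D=D_{i-1}(x)$. If $C$ is an $i$-piece and $A\subset D$ is finite, then $\mathcal E_D(C)\le\mathcal E_D(A\cap C)$ by minimality. So $\mathcal E_D(A\cup C)\le\mathcal E_D(A)$ by \eqref{submod}. It follows that every finite union $A$ of $i$-pieces satisfies $\mathcal E_D(A)\le\mathcal E_D(\emptyset)=0$. Given a finite set $F\subset G$, let $A$ be the union of the $i$-pieces that meet $F$. Then $B_i(x)\cap F\subset A\subset B_i(x)\cap SS^{-1}F$, and hence
\[
|\{(k,g)\in K\times F:g\in B_i(x),\ kg\in D_i(x)\}|\le\lambda|A|\le\lambda|B_i(x)\cap SS^{-1}F|.
\]
Integrate over $x$, divide by $|F|$ and let $F$ run through a F{\o}lner sequence. This gives
\[
\sum_{k\in K}\mu(\mathbf B_i\cap k^{-1}\mathbf D_i)\le\lambda\,\mu(\mathbf B_i).
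\]

If $\hat c(kx)\ne\hat c(x)$, then either one of the points $x,kx$ lies in $\mathbf D_N$, or for some $i$ one of them lies in $\mathbf B_i$ and the other in $\mathbf D_i$. As $K$ is symmetric, the sum in (iii) is at most $2|K|\lambda+2\lambda=\epsilon$.
\end{proof}

We now isolate the consequence of minimality that is needed.

\begin{definition}
An action has \emph{small sections} if for every $\delta>0$ there is an open set $U$ that meets every orbit and satisfies $\sup_{\mu\in M_G(X)}\mu(U)<\delta$. A colouring $b$ is \emph{$\delta$-fine} on a set $\Omega\subset M_G(X)$ if $\mu(\partial b)<\delta$ and $\mu(b=l)<\delta$ for all $\mu\in\Omega$ and all colours $l$.
\end{definition}

\begin{lemma}\label{fine}
An action with small sections has, for every $\delta>0$, a colouring that is $\delta$-fine on $M_G(X)$.
\end{lemma}
\begin{proof}
Take $U$ as in the definition and a continuous $f:X\to[0,1]$ with $\{f>0\}=U$. The factor $Y$ defined by $f$ has weight less than $\delta$. It is covered by finitely many of the open sets $\{y:y_g>0\}$, and each of these has measure less than $\delta$. Apply Lemma \ref{brick} to this cover and pull the colouring back to $X$.
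\end{proof}

The number of colours in Lemma \ref{fine} is not controlled, and the set $R$ in Lemma \ref{smooth} depends on that number. On a compact set of ergodic measures, however, colours can be merged at little cost.

\begin{lemma}\label{merge}
Let $\Omega\subset E_G(X)$ be compact, let $b:X\to\{1,\dots,L\}$ be $\delta$-fine on $\Omega$, and let $N\geq1$. There is a colouring $c:X\to\{1,\dots,N\}$ such that, for every $\mu\in\Omega$,
\begin{enumerate}
\item $\mu(c=i)\le1/N+6\delta$ for all $i$;
\item $\mu(\partial c)\le6N\delta$;
\item $\mu(c\ne\theta\circ b)\le6N\delta$ for some map $\theta$, which may depend on $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{nbhd} there is an open set $W\supset\partial b$ with $\mu(W)<\delta$ for all $\mu\in\Omega$. The indicator function of $\{b\le l\}$ is continuous on $X\setminus W$. Extend it from there to a continuous $\varphi_l:X\to[0,1]$. Then $|\mu(\varphi_l)-\mu(b\le l)|<\delta$ on $\Omega$. By Lemma \ref{ergodic} and Markov's inequality there is a finite $F$ such that
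\[
\mu\big(\max_l|A_F\varphi_l-\mu(\varphi_l)|>\delta\big)<\delta\qquad(\mu\in\Omega).
\]
Define $\xi(x)=A_F\varphi_{b(x)}(x)$. This function takes values in $[0,1]$ and is continuous at every point outside $\partial b$. Put $c=r\circ\xi$, where $r(t)=\max\{1,\lceil Nt\rceil\}$.

Fix $\mu\in\Omega$, and let $\zeta(x)=\mu(b\le l)$ with $l=b(x)$. Then $|\xi-\zeta|\le2\delta$ outside a set of measure less than $\delta$. Each colour of $b$ has measure less than $\delta$, so $\mu(\zeta\in J)\le|J|+\delta$ for every closed interval $J$, where $|J|$ is its length. Therefore
\[
\mu(\xi\in J)\le|J|+6\delta.
\]
This proves (i). It also proves (ii), because $\partial c$ lies in the union of $\partial b$ and the sets $\{\xi=i/N\}$ for $1\le i<N$. Finally, if $r(\xi(x))\ne r(\zeta(x))$, then either $|\xi(x)-\zeta(x)|>2\delta$ or $\zeta(x)$ is within $2\delta$ of one of these points $i/N$. This event has measure at most $\delta+5(N-1)\delta$. Since $r\circ\zeta$ is a function of $b$, we obtain (iii).
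\end{proof}

\begin{proposition}\label{selector}
Suppose that the action has small sections, and let $\Omega\subset E_G(X)$ be compact. For every $N\geq1$, finite $K\subset G$ and $\gamma>0$ there is a colouring $c:X\to\{1,\dots,N\}$ such that
\[
\mu(c=i)\le1/N+\gamma,\qquad\mu(\partial c)\le\gamma,\qquad\mu(c\circ k\ne c)\le\gamma
\]
for all $\mu\in\Omega$, all $i$ and all $k\in K$.
\end{proposition}
\begin{proof}
Put $\delta=\gamma/(13N)$. Let $T$ be given by Lemma \ref{smooth} for $K$ and $\delta$. Fix an integer $N'>2|T|/\delta$, and let $R$ be the set given by that lemma for $N'$ colours. Applying Lemma \ref{merge} to a sufficiently fine colouring from Lemma \ref{fine}, we obtain $c_0:X\to\{1,\dots,N'\}$ with
\[
\mu(c_0=i)\le2/N'\quad\text{and}\quad\mu(\partial c_0)<\delta/|R|\qquad(\mu\in\Omega).
\]
Let $b=\hat c_0$. Then $\{b=i\}\subset T^{-1}\{c_0=i\}$ and $\partial b\subset R^{-1}\partial c_0$, so $b$ is $\delta$-fine on $\Omega$. Moreover $\mu(b\circ k\ne b)\le\delta$ for $k\in K$. Apply Lemma \ref{merge} again, now to $b$ and $N$. The resulting colouring $c$ has the first two properties, and by Lemma \ref{merge}(iii) it satisfies $\mu(c\circ k\ne c)\le12N\delta+\delta\le\gamma$.
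\end{proof}

\begin{theorem}\label{general}
Suppose that $E_G(X)$ is $\sigma$-compact. If the action has small sections, then it has the small boundary property. For free actions the converse also holds.
\end{theorem}
\begin{proof}
Assume that the action has small sections. By Lemma \ref{baire} it suffices to show that $\mathcal O(\Omega,\epsilon)$ is dense whenever $\Omega\subset E_G(X)$ is compact and $\epsilon>0$.

Let $h\in C(X,\mathbb R)$ and $\eta>0$. Choose $N$ and $\gamma>0$ with $1/N+(2N+3)\gamma<\epsilon$, and choose distinct $t_1,\dots,t_N\in(-\eta,\eta)$. The closed sets $h^{-1}(t_i)$ are pairwise disjoint. So there are continuous $\varphi_i:X\to[0,1]$ with $\varphi_i=1$ on $h^{-1}(t_i)$ and $\sum_i\varphi_i\le1$. By Lemma \ref{ergodic} there is a finite $K$ with $\int|A_K\varphi_i-\mu(\varphi_i)|\,d\mu<\gamma$ for all $i$ and all $\mu\in\Omega$. Let $c$ be given by Proposition \ref{selector}, and put $P_i=c^{-1}(i)$.

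For $\mu\in\Omega$ and $k\in K$ we have $\mu(kP_i\triangle P_i)\le\gamma$. Hence
\[
\mu(P_i\cap h^{-1}(t_i))\le\int_{P_i}\varphi_i\,d\mu\le\int_{P_i}A_K\varphi_i\,d\mu+\gamma\le\mu(P_i)\mu(\varphi_i)+2\gamma.
\]
Summing over $i$ gives
\[
\sum_i\mu(P_i\cap h^{-1}(t_i))\le1/N+(2N+1)\gamma.
\]
Choose an open set $W\supset\partial c$ with $\mu(W)<2\gamma$ for all $\mu\in\Omega$. The function $x\mapsto t_{c(x)}$ is continuous on $X\setminus W$, and it extends from there to a continuous $\tau:X\to[-\eta,\eta]$. The zero set of $h-\tau$ lies in $W\cup\bigcup_i(P_i\cap h^{-1}(t_i))$. So $h-\tau\in\mathcal O(\Omega,\epsilon)$, as required.

Conversely, let a free action have the small boundary property, and let $\delta>0$. Sufficiently invariant subsets of $G$ are large. So by Theorem \ref{ks} there is a castle with open bases whose shapes all have more than $1/\delta$ elements and whose complement has measure less than $\delta$ for every invariant measure. Let $U$ be the union of the bases and a neighbourhood of this complement given by Lemma \ref{nbhd}. Then $U$ meets every orbit, and $\mu(U)<2\delta$ for all $\mu\in M_G(X)$.
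\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
There is nothing to prove if $X$ is finite. Otherwise there is no finite orbit, so every point is null for every invariant measure. By Lemma \ref{nbhd} it has open neighbourhoods of uniformly small measure, and by minimality these meet every orbit. Thus Theorem \ref{general} applies.
\end{proof}

We end the section with two examples concerning the hypotheses of Theorem \ref{A}. The first uses a standard Borsuk--Ulam argument; see \cite{TTY} for related obstructions to the marker property.

\begin{example}\label{nonminimal}
Let $G=\bigoplus_{k\geq1}\mathbb Z/2$ act on $X=\prod_{k\geq1}S^{2^k}$ by the antipodal maps of the factors. The action is free. Its ergodic measures are the Haar measures on the orbits of the compact group $\prod_k\mathbb Z/2$, so $E_G(X)$ is compact.

Let $f\in C(X,\mathbb R)$, and fix all coordinates after the $n$th. The nonconstant Fourier coefficients of $g\mapsto f(gx)$ on $(\mathbb Z/2)^n$ form a section of a sum of line bundles over $\prod_{k\le n}\mathbb{RP}^{2^k}$. The top Stiefel--Whitney class of this sum is
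\[
\prod_{\emptyset\ne J\subset\{1,\dots,n\}}\ \sum_{k\in J}t_k\ \in\ \mathbb F_2[t_1,\dots,t_n]/(t_k^{2^k+1}).
\]
It is nonzero, since its lexicographically leading monomial for $t_n>\dots>t_1$ is $\prod_kt_k^{2^{k-1}}$. So the section has a zero, and $f$ is constant on some $(\mathbb Z/2)^n$-orbit. Passing to a limit point as $n\to\infty$, we find that $f$ is constant on some $G$-orbit.

If an open set $U$ meets every orbit, apply this to a function $f$ with $\{f>0\}=U$. Then $U$ contains an orbit closure, so $\mu(U)=1$ for some invariant $\mu$. By Theorem \ref{general} the small boundary property fails.
\end{example}

The second example is a variant of the construction of minimal systems in \cite{LW}. It shows that the dimension hypothesis in \cite{KKP} cannot be removed for arbitrary groups.

\begin{example}\label{kazhdan}
Let $\Gamma$ be an infinite residually finite group with property (T), such as $SL_3(\mathbb Z)$. By \cite{GW}, the ergodic measures of any action of $\Gamma$ on a compact metrizable space form a compact set. We construct a free minimal action of $\Gamma$ without the small boundary property.

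Let $Y=\varprojlim\Gamma/\Gamma_k$, where $(\Gamma_k)$ is a decreasing sequence of finite index normal subgroups with trivial intersection. Let $m$ be its Haar measure and $\mathcal Q_k$ its partition into the fibres over $\Gamma/\Gamma_k$. Let $F_n$ be finite sets increasing to $\Gamma$. We build clopen sets $\emptyset=O_0\subset O_1\subset\cdots$ and a locally constant function $v:O=\bigcup_nO_n\to[-1,1]$.

Given $O_{n-1}$ and $v$ on it, choose $k_n\geq n$ such that $O_{n-1}$ is a union of cells of $\mathcal Q_{k_n}$ on each of which $v$ is constant. Choose a finite $1/n$-dense set of patterns $p\in[-1,1]^{F_n}$. For each cell $C\in\mathcal Q_{k_n}$ and each pattern $p$, choose a nonempty clopen set $C_p\subset C$. By taking small neighbourhoods of points in distinct orbits, we arrange that all the sets $gC_p$ with $g\in F_n$ are pairwise disjoint and have total measure less than $2^{-n-1}$. Add these sets to $O_{n-1}$ to form $O_n$, and put $v=p_g$ on each $gC_p$ that is disjoint from $O_{n-1}$. Then $m(O)\le1/2$. Let
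\[
X=\{(y,z)\in Y\times[-1,1]^\Gamma:z_g=v(gy)\text{ whenever }gy\in O\},
\]
with the action $h(y,z)=(hy,(z_{gh})_g)$. This space is compact and the action is free.

To see that it is minimal, fix $(y,z)\in X$ and $n$. Let $C\in\mathcal Q_{k_n}$ contain $y$, and let $p$ be a pattern within $1/n$ of $z|_{F_n}$. Every orbit contains a point $(y',z')$ with $y'\in C_p$. For $g\in F_n$ we then have $z'_g=z_g$ if $gC\subset O_{n-1}$, and $z'_g=p_g$ otherwise. So every orbit accumulates at $(y,z)$.

Suppose that the small boundary property holds. Then there is an open set $V$ with $\{z_e=1\}\subset V\subset\{z_e>0\}$ whose boundary is null for all invariant measures. Let $\phi=d(\cdot,X\setminus V)-d(\cdot,V)$, so that $\phi^{-1}(0)=\partial V$. For $u\in[-1,1]^{\mathcal Q_k}$, let $\tilde u$ be the function on $Y$ equal to $v$ on $O$ and to $u_C$ on $C\setminus O$. The Borel map $\iota_u(y)=(y,(\tilde u(gy))_g)$ from $Y$ to $X$ is equivariant. The integral $\int_{C\setminus O}\phi\circ\iota_u\,dm$ is continuous in $u$. It is nonnegative when $u_C=1$ and nonpositive when $u_C=-1$. By the Poincar\'e--Miranda theorem, there is a $u=u(k)$ for which these integrals vanish for all $C\in\mathcal Q_k$.

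Let $\eta>0$. Choose a finite set $F$ such that, for large $k$, the values of $\phi$ differ by less than $\eta$ at any two points that lie over the same cell of $\mathcal Q_k$ and have the same $F$-coordinates. Choose $n$ with $|F|\,m(O\setminus O_n)<\eta$. For large $k$, the $F$-coordinates of $\iota_u(y)$ are constant on $C\setminus F^{-1}(O\setminus O_n)$ for each $C\in\mathcal Q_k$. So $\phi\circ\iota_u$ is within $\eta'=\eta(1+2\|\phi\|_\infty)$ in $L^1(m)$ of a function that is constant on cells. By the choice of $u$ this gives $\int_{Y\setminus O}|\phi\circ\iota_u|\,dm\le2\eta'$.

These integrals therefore tend to $0$ as $k\to\infty$. Any limit point $\mu$ of the invariant measures $(\iota_{u(k)})_*m$ then satisfies $\mu(|\phi|\le t)\geq1/2$ for all $t>0$. So $\mu(\partial V)\geq1/2$, a contradiction.
\end{example}

\section{The uniform Rokhlin property and mean dimension}

This section proves Theorem \ref{C}. Lemma \ref{merge} is no longer available, and we need another way to bound the number of colours. For a finite symmetric set $F\subset G\setminus\{e\}$, call a set $A$ \emph{$F$-separated} if $A\cap sA=\emptyset$ for all $s\in F$.

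The next proof runs Linial's colour reduction \cite{Linial} and restores the boundaries with Lemma \ref{brick} after each round. The number of rounds is not controlled, but the losses form a geometric series.

\begin{lemma}\label{linial}
Let $F\subset G\setminus\{e\}$ be finite, symmetric and nonempty. There is an $N$, depending only on $|F|$, with the following property. Every essentially free factor $Y$ of weight less than $\delta$ has a colouring $c:Y\to\{0,1,\dots,N\}$ such that $c^{-1}(a)$ is $F$-separated for $a\geq1$, and $\nu(c=0)<2\delta$ and $\nu(\partial c)<\delta$ for all $\nu\in M_G(Y)$.
\end{lemma}
\begin{proof}
Call an open cover $O_0,O_1,\dots,O_{8^k}$ of $Y$ a \emph{$(k,\lambda)$-cover} if $O_a$ is $F$-separated for $a\geq1$ and $\nu(O_0)<\lambda$ for all $\nu\in M_G(Y)$. Empty members are allowed. The closed set $\bigcup_{s\in F}\Fix(s)$ is null, and each point outside it has an $F$-separated neighbourhood. So by Lemma \ref{nbhd} and compactness there is a $(k,\delta)$-cover for every large $k$.

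Let $k_0$ be least with $2^{k_0}\geq4|F|$. We claim that for $k>k_0$, a $(k,\lambda)$-cover yields a $(k-1,\lambda+4|F|\delta2^{-k})$-cover. Granting this and descending to $k_0$, we obtain a $(k_0,2\delta)$-cover. Lemma \ref{brick} then gives the required colouring with $N=8^{k_0}$.

To prove the claim, put $q=2^k$. By Lemmas \ref{brick} and \ref{nbhd} there are open sets $V_a$ covering $Y$ with $\overline{V_a}\subset O_a$ and $\sum_a\nu(\overline{V_a})<1+\delta$ for all $\nu$. The function $\omega=\sum_a1_{\overline{V_a}}$ is upper semicontinuous and at least $1$, and $\nu(\omega-1)<\delta$. Consider the closed set
\[
Z=\Big\{y:\sum_{s\in F}\omega(sy)\geq q/2\Big\}.
\]
On $Z$ we have $\sum_{s\in F}(\omega(sy)-1)\geq q/4$, so $\nu(Z)<4|F|\delta/q$ for all $\nu$. Let $O'_0$ be the union of $O_0$ and an open neighbourhood of $Z$ that satisfies the same bound.

Let $p_1,\dots,p_{q^3}$ be the polynomials of degree at most $2$ over the field $\mathbb F_q$. For $u,v\in\mathbb F_q$ put
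\[
W_{u,v}=\bigcup\{V_a:a\geq1,\ p_a(u)=v\},\qquad O'_{u,v}=W_{u,v}\setminus F\overline{W_{u,v}}.
\]
The sets $O'_{u,v}$ are open and $F$-separated. There are $4^k\le8^{k-1}$ of them, as $k\geq3$.

It remains to see that they cover $Y\setminus O'_0$. A point $y$ of this set lies in $V_a\setminus Z$ for some $a\geq1$. Fewer than $q/2$ indices $b\geq1$ satisfy $Fy\cap\overline{V_b}\ne\emptyset$, and $a$ is not among them because $O_a$ is $F$-separated. For each such $b$, the polynomials $p_a$ and $p_b$ agree at no more than two points. Hence there is a $u$ with $p_b(u)\ne p_a(u)$ for all such $b$. Then $y\in O'_{u,p_a(u)}$.
\end{proof}

\begin{proposition}\label{urp}
An action that has essentially free factors of arbitrarily small weight has the URP.
\end{proposition}
\begin{proof}
Let $\epsilon>0$, and let $K\ne\{e\}$ be finite with $e\in K=K^{-1}$. Take $T$ from Lemma \ref{smooth} for $K$ and $\epsilon^2/2$. Take $N$ from Lemma \ref{linial} for $F=TKT^{-1}\setminus\{e\}$, and then $R$ from Lemma \ref{smooth} for the colours $0,\dots,N$. Choose $\delta>0$ with $|T|(3+|T||R|)\delta<\epsilon/2$. Apply Lemma \ref{linial} to an essentially free factor of weight less than $\delta$. Let $c$ be the pullback to $X$ of the resulting colouring, and form $\hat c$.

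For $v\in X$ with $c(v)\geq1$ put
\[
S(v)=\{s\in T^{-1}:\hat c(sv)=c(v)\}.
\]
By Lemma \ref{smooth}(i), every $x$ with $\hat c(x)\geq1$ has the form $sv$ with $s\in S(v)$. Suppose that $ksv=s'v'$, where $k\in K$, $s\in S(v)$, $s'\in S(v')$ and $c(v)=c(v')$. Then $(s')^{-1}ks$ lies in $F\cup\{e\}$ and sends $v$ to $v'$. Since the colour class is $F$-separated, $ks=s'$ and $v=v'$. Taking $k=e$, we see that the representation $x=sv$ is unique. For general $k\in K$ we see that
\begin{equation}\label{edge}
s\in S(v)\ \text{ and }\ ks\notin S(v)\quad\Longrightarrow\quad\hat c(ksv)\ne\hat c(sv).
\end{equation}

Outside the closed set $Z=\partial c\cup T\partial\hat c$, both $c(v)$ and $S(v)$ are locally constant. So for nonempty $S\subset T^{-1}$ the set
\[
V_S=\{v\in X\setminus Z:c(v)\geq1,\ S(v)=S\}
\]
is open. By uniqueness the towers $(S,V_S)$ form a castle. Its complement lies in $T^{-1}(Z\cup c^{-1}(0))$, which has measure less than $\epsilon/2$ for every $\mu\in M_G(X)$. By \eqref{edge} and Lemma \ref{smooth}(iii),
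\[
\sum_S|KS\setminus S|\,\mu(V_S)\le\epsilon^2/2.
\]
So the towers whose shapes are not $(K,\epsilon)$-invariant have total measure at most $\epsilon/2$. Discard them.

The complement of the remaining castle is closed, and by Lemma \ref{nbhd} it has an open neighbourhood $W$ with $\mu(W)<\epsilon$ for all $\mu$. The levels form a disjoint open cover of $X\setminus W$, so each $sV_S\setminus W$ is compact. Replace each $V_S$ by an open set that contains $\bigcup_{s\in S}(V_S\setminus s^{-1}W)$ and whose closure lies in $V_S$. This gives the required castle.
\end{proof}

To find essentially free factors under condition (ii) of Theorem \ref{C}, we cut at distinct levels once more.

\begin{lemma}\label{section}
Let $G\curvearrowright X$ be minimal and free, and let $H$ be an infinite normal subgroup of a finite index subgroup $G_0$ of $G$. For every $r\geq1$ there is a closed set $M$ that meets every $H$-orbit and satisfies $\mu(M)\le2/r$ for all $\mu\in M_G(X)$.
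\end{lemma}
\begin{proof}
Fix $x_0\in X$ and $F\subset H$ with $|F|=r$, and write $G=\bigsqcup_iG_0g_i$. By freeness the points $hg_ix_0$, for $h\in F$ and all $i$, are distinct. So there is a continuous $f:X\to[0,1]$, equal to $1$ near each $g_ix_0$, such that the sets $h\{f>0\}$ for $h\in F$ are pairwise disjoint. By minimality and compactness there are $s_1,\dots,s_L\in G_0$ with $\max_lf(s_lx)=1$ for all $x$.

The function $\bar f(x)=\sup_{h\in H}f(hx)$ is lower semicontinuous. Since $H$ is normal in $G_0$, each $\bar f\circ s_l$ is $H$-invariant. Choose distinct $t_1,\dots,t_L\in(0,1)$ and put
\begin{align*}
M_l&=\{x:f(s_lx)\geq t_l,\ \bar f(s_jx)\le t_j\text{ for all }j<l\},\\
M'_l&=\{x:\bar f(s_lx)\geq t_l,\ \bar f(s_jx)\le t_j\text{ for all }j<l\}.
\end{align*}
The set $M=\bigcup_lM_l$ is closed. Given $x$, let $l$ be least with $\bar f(s_lx)>t_l$, and choose $h\in H$ with $f(hs_lx)>t_l$. Then $s_l^{-1}hs_lx\in M_l$. So $M$ meets every $H$-orbit.

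The $H$-invariant set $M'_l$ contains the $r$ disjoint sets $s_l^{-1}hs_lM_l$ for $h\in F$. A point $x$ of $M'_l\cap M'_{l'}$ with $l<l'$ satisfies $\bar f(s_lx)=t_l$. Hence
\[
r\,\mu(M)\le\sum_l\mu(M'_l)\le1+\sum_l\mu(\bar f=t_l)\le2.\qedhere
\]
\end{proof}

\begin{proposition}\label{factors}
Under the hypotheses of Theorem \ref{C}, there is an essentially free factor of weight less than $\delta$ for every $\delta>0$.
\end{proposition}
\begin{proof}
Assume (i), and fix $x_0\in X$. By Lemma \ref{nbhd} there are continuous $f_n:X\to[0,1]$ for $n\geq1$, with $f_n(x_0)=1$ and supports shrinking to $x_0$, such that $\mu(f_n>0)<2^{-n-1}\delta$ for all $\mu\in M_G(X)$. Let $\pi:X\to Y$ be the factor they define. Then $\pi^{-1}(\pi(x_0))=\{x_0\}$, so $\pi(x_0)$ has trivial stabilizer. As $Y$ is minimal, it is topologically free, and hence essentially free by (i).

Now assume (ii). Let $H$ be $H_1$ or $H_2$, and let $s\in G\setminus\{e\}$ be such that $\Sigma=\{hsh^{-1}:h\in H\}$ is finite. By freeness and compactness there are continuous $\psi_1,\dots,\psi_d:X\to[0,1]$ such that, for all $x\in X$ and $t\in\Sigma$, some $\psi_i$ separates $x$ from $tx$. By Lemmas \ref{section} and \ref{nbhd} there is a continuous $\chi:X\to[0,1]$ that equals $1$ on a set meeting every $H$-orbit and has $\sup_\mu\mu(\chi>0)$ as small as we like. So the functions $\chi,\chi\psi_1,\dots,\chi\psi_d$ define a factor $\pi$ of arbitrarily small weight.

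The element $s$ has no fixed point in this factor. Indeed, suppose that $\pi(sx)=\pi(x)$. Choose $h\in H$ with $\chi(hx)=1$, and put $t=hsh^{-1}$. Then $\pi(thx)=\pi(hx)$. It follows that $\chi(thx)=1$ and that $\psi_i(thx)=\psi_i(hx)$ for all $i$, which is impossible.

Do this for each of the countably many pairs $(H,s)$, with weights whose sum is less than $\delta$, and let $Y$ be the factor defined by all the functions together. No element $s\ne e$ with finitely many conjugates under $H_1$, or under $H_2$, has a fixed point in $Y$. In particular, $H_1$ acts freely on $Y$ by (ii).

Let $\nu\in M_G(Y)$, and let $s$ have infinitely many conjugates under $H_1$. Their fixed point sets all have measure $\nu(\Fix(s))$, and $\Fix(t)\cap\Fix(t')\subset\Fix(t^{-1}t')$. If $s\in G_0$, then distinct conjugates $t,t'$ satisfy $t^{-1}t'\in H_1\setminus\{e\}$. Their fixed point sets are thus disjoint, and so $\nu(\Fix(s))=0$. This shows that $G_0$ acts freely $\nu$-almost everywhere. For general $s$, infinitely many of the conjugates lie in one left coset of $G_0$. Their fixed point sets have null intersections, and again $\nu(\Fix(s))=0$.
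\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The URP follows from Propositions \ref{urp} and \ref{factors}. The small boundary property implies mean dimension zero by \cite[Theorem 5.4]{LW}. The converse under the URP is due to Niu \cite{Niu2}, following \cite{Lind}, and we recall the argument.

Let $h\in C(X,\mathbb R)$ and $\eta,\epsilon>0$. Let $\mathcal U$ be a finite open cover on whose members $h$ oscillates by less than $\eta$. Take a castle $\{(S_i,\overline{V_i})\}$ as in the URP, with complement of measure less than $\epsilon$. We may choose its shapes so invariant that each $\bigvee_{s\in S_i}s^{-1}\mathcal U$ has a finite open refinement $\mathcal W_i$ of multiplicity at most $\epsilon|S_i|$. Let $(\rho_W)$ be a partition of unity subordinate to $\mathcal W_i$. Choose a real matrix $(a_{W,s})_{W\in\mathcal W_i,\,s\in S_i}$, all of whose square submatrices are invertible, with $|a_{W,s}-h(sx)|<2\eta$ for $x\in W$. Put
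\[
f(sx)=\sum_{W\in\mathcal W_i}\rho_W(x)a_{W,s}\qquad(x\in\overline{V_i},\ s\in S_i),
\]
and extend $f$ continuously to $X$ with $\|f-h\|_\infty\le2\eta$. A nontrivial combination of $j$ rows of the matrix has fewer than $j$ zero entries. So for each $x\in\overline{V_i}$, fewer than $\epsilon|S_i|$ of the values $f(sx)$ vanish. Hence $f\in\mathcal O(M_G(X),2\epsilon)$, and Lemma \ref{baire} applies.
\end{proof}

It remains to check condition (ii) for the groups listed in the introduction. If $G_0$ is infinite and solvable, let $H_1=H_2$ be the last infinite term of its derived series. This group has a finite commutator subgroup, and so its conjugacy classes are finite. For a product of two infinite groups, take the two factors. For a weakly branch group, let $G_0$ be the stabilizer of the first level of the tree, and let $H_1,H_2$ be the rigid stabilizers of two distinct vertices on that level.

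\section{Crossed product $C^\ast$-algebras}

We now pass from dynamics to crossed products, using two known results.

\begin{theorem}[{\cite[Theorem 12.4]{Kerr}}]\label{kerr}
If a minimal free action $G\curvearrowright X$ is almost finite, then $C(X)\rtimes_rG$ is $\mathcal Z$-stable.
\end{theorem}

Such a crossed product belongs to $\mathfrak C$. Indeed, it is unital, simple, separable, nuclear and infinite-dimensional, and it is stably finite because any invariant measure gives a faithful trace. It satisfies the UCT by \cite{Tu}, and $\mathcal Z$-stability implies finite nuclear dimension by \cite{CETWW}.

\begin{theorem}[{\cite[Theorem A]{NarPoly}}]\label{poly}
Every minimal action of a finitely generated group of polynomial growth on a compact metrizable space has dynamical comparison.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{B}]
The action has the small boundary property by Theorem \ref{A}, so it is almost finite by Theorem \ref{ks}. Now apply Theorem \ref{kerr} and the remark after it.
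\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
By Gromov's theorem $G$ is virtually nilpotent, so Theorem \ref{C} applies. Thus mean dimension zero is equivalent to the small boundary property. By Theorems \ref{poly} and \ref{ks}, the latter is equivalent to almost finiteness. The remaining assertions follow from Theorem \ref{kerr}, the remark after it, and Theorem \ref{A}.
\end{proof}

In a recent preprint, Elliott and Niu \cite[Remark 1.2]{EN2} show that a minimal free action with the URP has the small boundary property if its crossed product is $\mathcal Z$-stable. By Theorem \ref{C}, their result makes the two conditions in Corollary \ref{D} equivalent to $\mathcal Z$-stability as well.

\end{document}
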